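\documentclass[12pt,letterpaper]{amsart}
\usepackage{mathpazo,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hC}{\widehat{C}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

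\begin{document}
\title[Non-formal quantization of affine symplectic varieties]{Non-formal quantization of affine symplectic varieties and the Gauss--Manin connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be the open symplectic leaf of a projective Poisson manifold $M$ with $H^2(M,\OO_M)=0$ whose degeneracy locus is the support of an ample divisor. We prove that the canonical deformation quantization of $Y$ converges: it comes from a holomorphic family of finitely generated algebras. More generally, for the Fedosov quantizations built on $M$, convergence is governed by that of the characteristic class. This covers all generically symplectic Poisson Fano manifolds, and it determines the affine symplectic surfaces with a non-formal quantization of finite type. We also show that, if no finiteness is required, every prequantized compact K\"ahler manifold has a dense algebra of functions with a star product which is polynomial in $\hbar$ and acts on the geometric quantization.
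\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A deformation quantization of a symplectic manifold $X$ is an algebra over formal power series in $\hbar$, whereas a geometric quantization is a Hilbert space attached to a number $\hbar=1/k$. The first can act on the second only after $\hbar$ has been given a value. One therefore looks for a dense algebra of functions on which the star product converges. This is the problem of \emph{non-formal} quantization; see \cite{Waldmann} for a survey.

For a K\"ahler manifold $X$, Chan, Leung and Li \cite{CLL} found a sheaf of functions on which a Fedosov star product is polynomial in $\hbar$, and identified its value at $\hbar=1/k$ with a sheaf of twisted differential operators. Their solution is local. On a curve of genus at least two, for instance, the only global sections are the constants. The brane quantization of Gukov and Witten \cite{GW} suggests a global form of the problem. One embeds $X$ as a real locus in an affine symplectic variety $(Y,\omega)$, and asks for an actual deformation of the finitely generated algebra $\OO(Y)$. Twisted differential operators correspond to twisted cotangent bundles. Other complexifications have been treated through explicit formulas: Hermitian symmetric spaces in \cite{CGR}, toric varieties in \cite{BG}, semi-flat fibrations in \cite{CLLSY} and $A_n$-resolutions in \cite{SY}.

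The closest general result is due to Kontsevich \cite{K01}. When the Poisson structure extends to a suitable smooth compactification of $Y$, he showed that the canonical quantization preserves a filtration by finite-dimensional spaces. Its structure constants are still formal power series. For quadratic brackets he conjectured that they converge, and asked whether the inverse of quantization is given by periods. He explained the role of the Gauss--Manin connection in \cite{K08}, and Lindberg and Pym \cite{LP} carried this out for Poisson tori. Matviichuk, Pym and Schedler \cite{MPS} then proved convergence for the structures on projective space with a filtered log symplectic toric degeneration, by computing the algebras.

Artin approximation \cite{Artin} turns any of Kontsevich's filtered algebras into a convergent one which agrees with it to a prescribed finite order. But this changes the characteristic class, which is what ties the number $\hbar$ to the class of $\omega$. In this paper we obtain convergence without changing the quantization, and without knowing the algebra explicitly.

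\begin{thm}[= Theorem \ref{thm:main} + Lemma \ref{lem:evaluate}]\label{thm:intro-main}
Let $M$ be a projective Poisson manifold with $H^2(M,\OO_M)=0$ whose degeneracy locus is the support of an ample divisor $D$. Let $Y=M\setminus D$. Replace $D$ by a large multiple and put $\OO_{\le m}=H^0(M,\OO(mD))\subset\OO(Y)$. Then the canonical quantization of $Y$ is equivalent to a product $\star$ with convergent structure constants:
$$
\OO_{\le l}\star\OO_{\le m}\subset\OO_{\le l+m}\otimes\C\{\hbar\}.
$$
Its Rees algebra extends to a flat holomorphic family of finitely generated graded algebras over a disc $|\hbar|<\varepsilon$.
\end{thm}

The divisor may be non-reduced and arbitrarily singular. In particular, the theorem applies to every Fano manifold with a generically symplectic Poisson structure.

We deduce Theorem \ref{thm:intro-main} from a criterion which involves no compactification. A \emph{model} of a formal quantization is a flat deformation of a finitely generated Rees algebra of $\OO(Y)$ which induces it (Definition \ref{def:model}). A model is \emph{tame} if Hochschild homology is unchanged by $\hbar$-adic completion (Definition \ref{def:tame}).

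\begin{thm}[= Theorem \ref{thm:criterion}]
Suppose that a formal quantization of a smooth affine symplectic variety has a tame model over $\C[[\hbar]]$. Then it has a tame model over $\C\{\hbar\}$ if and only if its characteristic class converges.
\end{thm}

The quantum torus $xy=qyx$ shows the mechanism. The algebra depends algebraically on $q$, and $\hbar=\log q$ solves a linear differential equation in $q$. In general, a model has finitely many parameters, so it is a formal arc in an algebraic family of algebras. Tameness makes the cyclic homology of this family a flat bundle of finite rank, which is trivial along the arc. We show that the flat sections converge on a thin neighborhood of the arc. Prescribing the characteristic class then becomes an \emph{analytic} equation on the parameters, and approximation can be applied to that equation.

In dimension two we obtain a complete answer.

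\begin{thm}[= Theorem \ref{thm:surfaces}]
A smooth affine symplectic surface has a quantization with a convergent model if and only if, on some smooth projective compactification, the symplectic form has a pole along every boundary curve.
\end{thm}

Finally, if the finiteness condition is dropped, the global version of the problem in \cite{CLL} always has a solution.

\begin{thm}[= Theorem \ref{thm:free}]\label{thm:intro-free}
Let $X$ be a compact connected K\"ahler manifold of positive dimension with a prequantum line bundle $L$. The Berezin--Toeplitz star product is equivalent to a bidifferential star product which is polynomial in $\hbar$ on a dense Poisson subalgebra $\PP\subset C^\infty(X)$. At $\hbar=1/k$ the algebra $\PP$ maps onto $\End H^0(X,L^{\otimes k})$, by operators asymptotic to Toeplitz operators.
\end{thm}

The algebras in Theorem \ref{thm:intro-free} are free for $\hbar\ne0$, so they remember nothing about $X$. This is why we insist on models. We note three limits of Theorem \ref{thm:intro-main}. It concerns small $\hbar$. It identifies the quantization of $Y$, and does not assert that the convergent graded algebra is isomorphic to the formal one. It does not construct an action on Hilbert spaces.

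\subsection*{Conventions}
\begin{itemize}
\item We write $R=\C\{\hbar\}$ and $\hR=\C[[\hbar]]$. Their fraction fields are $K$ and $\hK$.
\item $Y$ is a connected smooth affine variety of dimension $2n>0$, with an algebraic symplectic form $\omega$ and Poisson bivector $\pi$. Sheaves are taken in the analytic topology.
\item Hochschild chains $C_\bullet$ and cochains $C^\bullet$ are normalized and taken over the base ring. The cyclic complex is $CC_\bullet$. We write $I:C_\bullet\to CC_\bullet$ for the inclusion and $u:CC_\bullet\to CC_{\bullet-2}$ for the periodicity operator.
\item Signs written $\pm$ depend only on conventions and play no role.
\end{itemize}

\section{Models of finite type via Fedosov quantization}

A \emph{formal quantization} of $Y$ is a flat, $\hbar$-adically complete $\hR$-algebra $\hA$ with $\hA/\hbar\hA=\OO(Y)$ and $[a,b]\equiv\hbar\{a,b\}$ modulo $\hbar^2$. An \emph{equivalence} is an isomorphism which is the identity modulo $\hbar$. By the Hochschild--Kostant--Rosenberg (HKR) theorem, polydifferential cochains compute the Hochschild cohomology of $\OO(Y)$. So $\hA$ can be presented as $\OO(Y)[[\hbar]]$ with a bidifferential star product.

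\begin{rmk}\label{rmk:differential}
An equivalence $\sum\hbar^k\varphi_k$ between bidifferential products is automatically differential. Indeed, by induction on $k$, the expression $\varphi_k(fg)-f\varphi_k(g)-\varphi_k(f)g$ is bidifferential. Hence the commutators of $\varphi_k$ with multiplication operators have bounded order. The same holds modulo any power of $\hbar$.
\end{rmk}

\subsection{Models and their evaluation}
\

Consider an exhaustive algebra filtration $\C=\OO_{\le0}\subset\OO_{\le1}\subset\cdots$ of $\OO(Y)$ whose Rees algebra $S=\bigoplus_m\OO_{\le m}t^m$ is finitely generated. Over $\hR$, the following notion is that of a semi-formal deformation in \cite{K01}.

\begin{defn}\label{def:model}
Let $B$ be $R$ or $\hR$. A \emph{model} of $\hA$ over $B$ is a graded $B$-algebra $\RR$ with free graded pieces of finite rank, together with an identification $\RR/\hbar\RR=S$ and a central lift $t\in\RR_1$ of $t\in S_1$. We require the $\hbar$-adic completion of
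$$
A:=\RR/(t-1)=\RR[t^{-1}]_0
$$
to be equivalent to $\hA$. A model over $R$ is called \emph{convergent}.
\end{defn}

The algebra $S$ has a finite homogeneous presentation as an associative algebra, with $t$ among the generators. Lift the generators to $\RR$. By flatness the relations lift too, and by Nakayama's lemma in each degree they give a finite presentation of $\RR$. Choose monomials in the generators which form a basis of $S/tS$, and call them \emph{basic}. Their products with the powers of $t$ form a basis of $\RR$. Hence the basic monomials form a basis of $A$.

\begin{lem}\label{lem:evaluate}
A convergent model extends to a flat holomorphic family of finitely generated graded algebras $\RR_\hbar$, with central element $t$, over a disc $\Delta$. The structure constants of $A$ are meromorphic on $\Delta$. For all but countably many $\hbar\in\Delta$, the basic monomials form a basis of $\RR_\hbar/(t-1)$.
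\end{lem}
\begin{proof}
Choose $\Delta$ so that the coefficients of the relations lie in the ring $B$ of functions holomorphic near $\overline\Delta$. This is a principal ideal domain. Let $\RR_B$ be the $B$-algebra with the same presentation, divided by its $B$-torsion. Its graded pieces are free of finite rank, and $\RR_B\otimes_BR=\RR$. In each degree, the chosen basis of $\RR$ remains a basis outside a finite subset of $\Delta$.
\end{proof}

Write $\hC_\bullet(\hA)$ for the $\hbar$-adically completed Hochschild complex.

\begin{defn}\label{def:tame}
A model over $\hR$ is \emph{tame} if $C_\bullet(A)\to\hC_\bullet(\hA)$ is a quasi-isomorphism. A convergent model is tame if its base change to $\hR$ is tame.
\end{defn}

This map is an isomorphism modulo $\hbar$, so tameness can be tested after inverting $\hbar$.

\subsection{Fedosov connections on a Poisson compactification}
\

\begin{defn}
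A \emph{Poisson compactification} of $Y$ is a projective manifold $M\supset Y$ such that $M\setminus Y$ is the support of an effective ample divisor $D$, and $\pi$ extends holomorphically to $M$ and is degenerate along $D$.
\end{defn}

Fix such an $M$ with $H^2(M,\OO_M)=0$, and put $L=\OO(D)$. After replacing $D$ by a multiple, we have $H^1(M,L^m)=0$ for all $m\geq1$. Let
$$
S=\bigoplus_{m\ge0}H^0(M,L^m),\qquad Z=\operatorname{Spec}S\setminus\{0\}.
$$
Thus $Z$ is the complement of the zero section in $L^{-1}$, and $t$ identifies $Z|_Y$ with $Y\times\C^*$. Hamiltonian flows preserve the rank of $\pi$, so they are tangent to $D$. If $h$ is a local equation of $D$, then $s=t/h$ is a fiber coordinate, and $\{s,f\}=-s\{h,f\}/h$ is regular. So $\pi$ extends to a $\C^*$-invariant Poisson structure on $Z$, with $t$ as a Casimir function.

We will quantize $Z$ by Fedosov's method \cite{Fedosov}, in the form given to it for Poisson manifolds in \cite{CFT,Dolgushev}. Let $W=\C[[y^1,\dots,y^d]]$. Let $\mathfrak T$, $\mathfrak D$, $\mathfrak C$ and $\mathfrak F$ denote its polyvector fields, polydifferential cochains, completed Hochschild chains and differential forms.

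\begin{thm}[Kontsevich \cite{K03}, Shoikhet \cite{Shoikhet}; see also \cite{Dolgushev,Willwacher}]\label{thm:formality}
There are an $L_\infty$-morphism $(\UU_k)_{k\ge1}:\mathfrak T\to\mathfrak D$ and a morphism $(\VV_k)_{k\ge0}:\mathfrak C\to\mathfrak F$ of $L_\infty$-modules over $\mathfrak T$ with the following properties.
\begin{enumerate}
\item $\UU_1$ and $\VV_0$ are the HKR maps. All components are $GL_d$-equivariant polydifferential operators.
\item $\UU_k$ for $k\ge2$, and $\VV_k$ for $k\ge1$, vanish if one polyvector argument is a linear vector field. For $k\ge2$, $\UU_k$ also vanishes if all its arguments are vector fields, or if one is a constant.
\item Adjoin a variable $w$, and take polyvector arguments involving neither $w$ nor $\partial_w$. Then the new value of $\UU_k$ is the $w$-linear extension of the old one. If a chain $c$ does not involve $w$, then
$$\VV_k(\dots;w^jc)=w^j\VV_k(\dots;c).$$
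Here $w^j$ multiplies the zeroth tensor factor, and the right side is computed in the old variables.
\end{enumerate}
\end{thm}

Property (3) is read off from the graph formulas. The weights do not depend on $d$, and in Shoikhet's graphs an edge from the central vertex to the zeroth boundary vertex carries the zero form.

Take $d=\dim Z$. Let $\sA_m$ be the sheaf on $M$ of smooth forms $a$ on $Z$ such that $\lambda^*a=\lambda^ma$ for $\lambda\in\C^*$, and whose contraction with the anti-holomorphic Euler field is zero. For a $GL_d$-module $\mathfrak M$, let $\sA_m(\mathfrak M)$ denote such forms with values in the bundle associated to $\mathfrak M$ and $TZ$.

Choose a smooth, $\C^*$-invariant, torsion-free connection of type $(1,0)$ on $TZ$. It identifies the jets of holomorphic functions, polyvectors and forms with the bundles associated to $W$, $\mathfrak T$ and $\mathfrak F$. We write $j$ for the jet map. In a local invariant frame, the flat connection on jets is $d+\xi$, where $\xi$ is a $1$-form with values in formal vector fields. By the formal Poincar\'e lemma and the Dolbeault lemma, $\sA_m(W)$ is a fine resolution of $L^m$. Likewise, $\sA_m(\mathfrak F)$ resolves the holomorphic forms on $Z$ of weight $m$.

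The element $\alpha=\xi+\hbar\,j\pi$ satisfies the Maurer--Cartan equation. Let $\UU^\alpha$ and $\VV^\alpha$ be the twisted morphisms; for example,
$$
\UU^\alpha_k=\sum_{l\geq 0}\frac1{l!}\,\UU_{l+k}(\alpha,\dots,\alpha,-).
$$
These sums are finite in each order of $\hbar$. They do not depend on the frame, by (1) and (2). Let $\mu$ be the commutative product plus $\sum_{l\ge1}\UU_l(\alpha,\dots,\alpha)/l!$. The components of $d+\mu$ are a fiberwise product $\star$, a connection $\DD$ which is a derivation of $\star$, and, up to sign, a $W$-valued $2$-form $\Theta$. They satisfy
$$
\DD^2=[\Theta,-]_\star,\qquad\DD\Theta=0.
$$
Modulo $\hbar$ we have $\DD=d+\xi$ and $\Theta=0$.

Let $\beta=\sum_{k\ge0}\hbar^k\beta_k$ be a formal series of closed $2$-forms on $M$.

\begin{prop}\label{prop:fedosov}
There is a $1$-form $\gamma\in\Gamma(M,\sA_0(W))[[\hbar]]$ which solves the Fedosov equation
\begin{equation}\label{eq:fedosov}
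\Theta+\DD\gamma+\gamma\star\gamma=\beta.
\end{equation}
The flat sections of $\DD_\gamma=\DD+[\gamma,-]_\star$ of weights $m\ge0$ form a model $\RR$, over $\hR$, of a formal quantization $\hA_\beta$ of $Y$.
\end{prop}
\begin{proof}
Suppose that \eqref{eq:fedosov} holds modulo $\hbar^k$. By the Bianchi identity, the error in order $k$ is closed under $d+\xi$. It is exact because $H^2(M,\OO_M)=0$, so a term $\hbar^k\gamma_k$ removes it. Since $\beta$ is central, $\DD_\gamma$ is flat. The constant $1$ is flat. For $m\geq1$, every element of $S_m$ lifts order by order to a flat section, because $H^1(M,L^m)=0$. So $\RR_m$ is free and reduces to $S_m$.

To lift $t$, adjoin a fiber variable $w$ and put $v=(jt)\,\partial_w$. Since $t$ is a Casimir, $v$ is a cocycle for $d+[\alpha,-]$. Hence $\Xi=\UU_1^\alpha(v)$ is a cocycle, of weight $-1$ under scaling of $w$. No function has this weight, so $\Xi$ has no $0$-cochain component. It is therefore a fiberwise derivation of $\star$ which commutes with $\DD$, and it kills $W$. By (3), $w$ is central and $\DD w=0$. Thus
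$$
\hat t:=\Xi(w)
$$
is central and flat. It reduces to $jt$ by (2), and we take it as $t\in\RR_1$. Finally, the fiberwise commutator is $\hbar\{-,-\}$ modulo $\hbar^2$.
\end{proof}

For $\beta=0$ this is the Fedosov form of Kontsevich's construction, and we call $\hA_0$ the \emph{canonical quantization}. Our results hold for all choices of the connection and of $\gamma$.

\subsection{Hochschild homology of the Fedosov models}
\

\begin{thm}\label{thm:tame}
The model $\RR$ in Proposition \ref{prop:fedosov} is tame.
\end{thm}
\begin{proof}
The form $\gamma$ has degree zero in the dg Lie algebra $\sA_0(\mathfrak D)[[\hbar]]$. The gauge transformation $\exp(\pm\gamma)$ takes $d+\mu$ to the structure $d+\mu_\gamma$ with components $\star$, $\DD_\gamma$ and $\pm\beta$. For each weight $N$, we have maps of complexes
\begin{equation}\label{eq:chain}
C_\bullet(\RR)_N\xrightarrow{\ \iota\ }\mathsf C_N^\gamma\xrightarrow{\ \cong\ }\mathsf C_N\xrightarrow{\ \VV_0^\alpha\ }\mathsf F_N\xleftarrow{\ j\ }\big(\Gamma(Z,\Omega^\bullet)_N\otimes\hR,\ \hbar L_\pi\big).
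\end{equation}
Here $\mathsf C_N$ and $\mathsf C_N^\gamma$ are $\Gamma(M,\sA_N(\mathfrak C))[[\hbar]]$ with the differentials defined by $\mu$ and $\mu_\gamma$. The complex $\mathsf F_N$ is $\Gamma(M,\sA_N(\mathfrak F))[[\hbar]]$ with differential $d+L_\alpha$. The map $\iota$ forms the fiberwise tensor product of flat sections. It is a chain map because the scalar curvature $\beta$ acts by zero on normalized chains. The second map is the gauge transformation.

\emph{Step 1: in each fixed degree $p$, these maps are isomorphisms on homology for large $N$.} All the complexes are complete and torsion-free. So it suffices to prove the claim modulo $\hbar$, in degrees at most $p+1$.

For $\VV^\alpha_0$, filter by form degree and apply the fiberwise HKR theorem. For $j$, apply Serre vanishing on $M$. For $\iota$, compose with the fiberwise HKR quasi-isomorphism $\VV_0$. We are reduced to the map
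$$HH_p(S)_N\to\Gamma(Z,\Omega^p)_N.$$
The graded $S$-module $HH_p(S)$ is finitely generated, and its restriction to the smooth variety $Z$ is $\Omega^p$. Hence this map is bijective for large $N$.

\emph{Step 2: the isomorphisms commute with multiplication by $t$.} Let $\hat t$ act on the zeroth tensor factor through $\star$. This commutes with $\iota$. It also commutes with the gauge transformation, which only inserts $\gamma$ in later positions. The claim is clear for $j$.

Let $c$ be a cycle in $\mathsf C_N$. After adjoining $w$, the chain $wc$ is a cycle. Apply the $L_\infty$-module identity to the cocycle $v$ and the cycle $wc$. It says that
$$
\VV_0^\alpha\big(L_\Xi(wc)\big)-L_v\VV^\alpha_0(wc)
$$
is the boundary of $\pm\VV_1^\alpha(v;wc)$. Now $L_\Xi(wc)=\hat tc$. By Theorem \ref{thm:formality}(3),
$$L_v\VV_0^\alpha(wc)=L_v\big(w\VV_0^\alpha(c)\big)=(jt)\,\VV_0^\alpha(c).$$
This proves the claim.

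\emph{Step 3.} Take the direct limit over $N$ along multiplication by $t$. Hochschild homology commutes with central localization \cite[\S1.1]{Loday}, and $\RR[t^{-1}]=A[t^{\pm1}]$. By the K\"unneth formula we obtain
$$
HH_p(A)\oplus HH_{p-1}(A)\cong H_p(P\otimes\hR,\hbar L_\pi),\qquad P=\Omega^\bullet(Y)\oplus\tfrac{dt}t\,\Omega^\bullet(Y).
$$
The homology of $(P,L_\pi)$ is finite-dimensional, since the Poisson homology of $Y$ is its de Rham cohomology \cite{Brylinski}. So the right side is the sum of a free module of finite rank and a module killed by $\hbar$. Its direct summand $HH_p(A)$ has the same form.

A complex of free $\hR$-modules is homotopy equivalent to a sum of free resolutions of its homology modules. In our case, each resolution is the sum of a free module of finite rank and a complex $E\xrightarrow{\hbar}E$ with $E$ free. Completion is a quasi-isomorphism on both.
\end{proof}

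\section{Characteristic classes from the Gauss--Manin connection}

In this section we recover the characteristic class of a formal quantization from a line in a flat bundle. Proposition \ref{prop:period} is a form of the algebraic index theorem \cite{NT,K08,CFW}, and Lemma \ref{lem:torelli} follows Deligne \cite{Deligne,GR}. We give proofs because we need both statements for algebraic varieties.

\subsection{The Gauss--Manin connection}
\

Let $B$ be a commutative $\C$-algebra, and let $A$ be a $B$-algebra with a basis containing $1$. A derivation $\delta$ of $B$ acts on the coefficients of chains. Applying $\pm\delta$ to the structure constants gives a Hochschild $2$-cocycle $\phi_\delta$.

\begin{thm}[Getzler \cite{Getzler}]\label{thm:getzler}
With the appropriate sign of $\phi_\delta$, there is a chain map
$$
G_\delta=u\delta+i_{\phi_\delta}+uE_{\phi_\delta}:CC_\bullet(A)\to CC_{\bullet-2}(A)
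$$
which commutes with $u$. Here $i_\phi$ is the cap product and $E_\phi$ is a sum of cyclic insertions of $\phi$. On homology, $G_\delta$ is independent of the basis. The operators $u^{-1}G_\delta$ define a flat connection on periodic cyclic homology.
\end{thm}

Since $uI=0$, we have $G_\delta I=Ii_{\phi_\delta}$. Suppose that $HH_p(A)=0$ for $p>2n$. Then $u:HC_{p+2}\to HC_p$ is bijective for $p\ge2n$. So $HC_{2n}$ is the even periodic cyclic homology, with connection $\nabla_\delta=G_\delta u^{-1}$. The same formulas apply to the completed complexes below. For $\delta=\partial_\hbar$ we omit the subscript.

\subsection{The period of a formal quantization}
\

Present $\hA$ by a bidifferential star product. It extends to a sheaf of algebras $\OO_\star=\OO_Y[[\hbar]]$. Let $\CC^\bullet$ be its sheaf of polydifferential cochains. Let $\CC_\bullet$ be its sheaf of chains completed along the diagonal. Both have coefficients in $\hR$. We write $\mathbb H_p$ for hypercohomology in degree $-p$.

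\begin{lem}\label{lem:local}
\begin{enumerate}
\item Let $C$ be $\hC_\bullet(\hA)$, or $\CC_\bullet(U)$ for a Stein open set $U$ with finite-dimensional cohomology. Then $H_p(C)=0$ for $p>2n$, and each $H_p(C)$ is finitely generated modulo a submodule killed by $\hbar$.
\item The unit $\hK_Y\to\CC^\bullet[\hbar^{-1}]$ is a quasi-isomorphism. The complex $\CC_\bullet[\hbar^{-1}]$ has a single homology sheaf $\Lambda$. It lies in degree $2n$ and is a local system of rank one over $\hK$.
\item The map $H_p(\hC_\bullet(\hA))[\hbar^{-1}]\to\mathbb H_p(Y,\CC_\bullet[\hbar^{-1}])$ is bijective. The same holds for the cyclic complexes.
\end{enumerate}
\end{lem}
\begin{proof}
By the HKR theorem and homological perturbation, $C$ is homotopy equivalent to $\Omega^\bullet(U)[[\hbar]]$ with a differential $\hbar\partial$, where $\partial=\pm L_\pi+O(\hbar)$. For $\hC_\bullet(\hA)$, take algebraic forms on $U=Y$. The homology of $L_\pi$ in degree $p$ is $H^{2n-p}(U,\C)$ \cite{Brylinski}. A second perturbation shows that the homology of $\partial$ is finitely generated. This gives (1).

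In particular, the $\hbar$-adic spectral sequence of $C[\hbar^{-1}]$ has second page $H^{2n-\bullet}(U,\C)$ in each power of $\hbar$. For cochains the second page is $H^\bullet(U,\C)$. The filtrations are complete and exhaustive, so a map which is bijective on the second page is a quasi-isomorphism \cite[5.5.11]{Weibel}. Taking $U$ contractible gives (2).

For (3), embed $Y$ as a closed subvariety of an affine space, and put $Y_r=Y\cap\{|x|<r\}$. For large $r$, the inclusions of the Stein set $Y_r$ and of its compact closure into $Y$ are homotopy equivalences. By (2), we may compute the hypercohomology on $\overline{Y_r}$, where it commutes with inverting $\hbar$. Each $\CC_p$ is the limit of a surjective sequence of coherent sheaves, so it is acyclic on Stein sets. The hypercohomology is therefore
$$\varinjlim_{r'>r}H_p(\CC_\bullet(Y_{r'}))[\hbar^{-1}].$$
Now compare second pages, using the algebraic de Rham theorem. The cyclic case follows from Connes' exact sequence.
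\end{proof}

\begin{defn}\label{def:kappa}
The class $\kappa\in H^2(Y,\hK)$ is defined by $[\phi]=\kappa\cdot1$ in $\mathbb H^2(Y,\CC^\bullet[\hbar^{-1}])$, where $\phi=\pm\partial_\hbar\star$ is as in Theorem \ref{thm:getzler}.
\end{defn}

Equivalent quantizations have the same $\kappa$, by Remark \ref{rmk:differential}. Let $\widehat H$ be the completed cyclic homology of $\hA$ in degree $2n$, with $\hbar$ inverted. We call the image of $I$ in $\widehat H$ the \emph{Hodge line}.

\begin{prop}\label{prop:period}
The local system $\Lambda$ is trivial. There is an isomorphism $\widehat H\cong H^{\mathrm{ev}}(Y,\hK)$ which takes the Hodge line to $\hK\cdot1$, and $\nabla$ to $\partial_\hbar+\kappa\,\cup$. The series $\kappa$ has no term in $\hbar^{-1}$.
\end{prop}
\begin{proof}
Let $C$ be as in Lemma \ref{lem:local}(1). Then $\nabla$ is defined on its cyclic homology in degree $2n$ before $\hbar$ is inverted. After inverting $\hbar$, the image of this module is a finitely generated lattice preserved by $\nabla$. Hence there is a basis of flat sections.

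Apply this to a contractible Stein set $U$, where the cyclic homology in question is $\Lambda(U)$. The leading term in $\hbar$ of a non-zero element of $\Lambda(U)$ is a $2n$-form killed by $L_\pi$, so it is a constant multiple of $\omega^n$. There is a unique flat section for which this constant is $1$. These sections glue to a generator
$$c\in\Gamma(Y,\Lambda)=\mathbb H_{2n}(Y,\CC_\bullet[\hbar^{-1}]).$$

Put $c_i=u^{-i}Ic$ for $i\ge0$. These classes define a quasi-isomorphism from $\bigoplus_i\hK_Y[2n+2i]$ to the sheaf of cyclic complexes with $\hbar$ inverted. So the cyclic homology in degree $p$ is
$$
\bigoplus_{i\ge0}H^{2n+2i-p}(Y,\hK)\,c_i .
$$
For $p=2n$ this is the required isomorphism.

Cap product with a cycle representing $c$ is a morphism of complexes of sheaves which takes $1$ to $c$. Hence $i_\phi c=\kappa c$, and
$$
uGc_1=Gc_0=Ii_\phi c=\kappa c_0.
$$
It follows that $Gc_1=ac_0+\kappa c_1$ with $a\in\hK$. Restriction to $U$ shows that $a=0$. Applying $u^{-i}$ gives $Gc_{i+1}=\kappa c_{i+1}$. As $G$ is a $\C$-linear morphism of sheaves, it commutes with the action of $H^\bullet(Y,\C)$. Thus $\nabla(xc_i)=\kappa xc_{i+1}$ for $x\in H^{2i}(Y,\C)$.

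Finally, $\widehat H$ has a basis of flat sections, so it has a flat section $1+x_2+x_4+\cdots$. Then $\kappa=-\partial_\hbar x_2$ has no residue.
\end{proof}

\begin{defn}
The \emph{characteristic class} $\theta\in H^2(Y,\hK)$ of $\hA$ is the primitive of $\kappa$ with zero constant term.
\end{defn}

Up to sign and its constant term, this is the usual class of Deligne and Fedosov \cite{Deligne,GR}. The flat sections of $\widehat H$ are the elements $e^{-\theta}x$ with $x\in H^{\mathrm{ev}}(Y,\C)$. Therefore
\begin{equation}\label{eq:period}
\text{in this flat frame, the Hodge line is spanned by }e^\theta.
\end{equation}
The triviality of $\Lambda$ also shows that $H_p(\hC_\bullet(\hA))[\hbar^{-1}]$ has dimension $b_{2n-p}(Y)$. So the spectral sequence in Lemma \ref{lem:local} degenerates at the second page for $\hC_\bullet(\hA)$.

\begin{lem}\label{lem:torelli}
Suppose that $\hA$ and $\hA'$ are equivalent modulo $\hbar^m$, where $m\ge3$. Then $\theta'\equiv\theta$ modulo $\hbar^{m-2}$. If $\theta'=\theta$, then $\hA$ and $\hA'$ are equivalent.
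\end{lem}
\begin{proof}
By Remark \ref{rmk:differential}, we may take bidifferential products which agree modulo $\hbar^m$. By associativity, their difference in order $m$ is a coboundary plus the bivector dual to a closed $2$-form $\eta$. If $\eta$ is exact, this difference is removed by an equivalence $1+\hbar^{m-1}\zeta+\cdots$, where the vector field $\zeta$ is dual to a primitive of $\pm\eta$.

Cover $Y$ by Stein sets $U_i$ with contractible intersections. Iterating the above gives isomorphisms $T_i:\OO_\star\to\OO_{\star'}$ on $U_i$. Symplectic vector fields on $U_{ij}$ are Hamiltonian, so
$$T_i^{-1}T_j=\Ad g_{ij},\qquad g_{ij}=1+\hbar^{m-2}f_{ij}+\cdots,$$
where $\pm df_{ij}$ is the difference of the local primitives of $\eta$. Thus $g_{ij}g_{jk}=e^{\tau_{ijk}}g_{ik}$ for constants $\tau_{ijk}$, and $[\tau]=\pm\hbar^{m-2}[\eta]+O(\hbar^{m-1})$.

On $U_i$, a primitive of $\phi$ corrects $\partial_\hbar$ to a derivation $\delta_i$ of $\OO_\star[\hbar^{-1}]$. We have $\delta_j-\delta_i=\ad d_{ij}$, and $\pm\kappa$ is represented by the constants $d_{ij}+d_{jk}-d_{ik}$. For $\star'$ we can use $T_i\delta_iT_i^{-1}$ and
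$$
d'_{ij}=T_i\big(d_{ij}-\delta_j(g_{ij})g_{ij}^{-1}\big).
$$
Applying $\delta_k=\delta_j+\ad d_{jk}$ to the identity $g_{ij}g_{jk}=e^{\tau_{ijk}}g_{ik}$ gives
$$
d'_{ij}+d'_{jk}-d'_{ik}=d_{ij}+d_{jk}-d_{ik}-\partial_\hbar\tau_{ijk}.
$$
Hence $\theta'-\theta=\pm\hbar^{m-2}[\eta]+O(\hbar^{m-1})$.

If $\theta'=\theta$, then $\eta$ has an algebraic primitive on $Y$, and we can increase $m$ by one. The successive equivalences converge $\hbar$-adically.
\end{proof}

\subsection{Characteristic classes of the Fedosov models}
\

\begin{prop}\label{prop:class}
The characteristic class of $\hA_\beta$ is
$$\theta=\pm\frac{[\omega]}\hbar\pm[\beta-\beta_0]\big|_Y.$$
\end{prop}
\begin{proof}
Let $\mathsf W=\sA_0(W)[[\hbar]]$, with $\star$ and $\DD_\gamma$. Since $\hat t$ is invertible over $Y$, we have a homomorphism $\iota$ from $\hA_\beta$ to the flat sections of $\mathsf W$ over $Y$. It reduces to $j$. The argument in Remark \ref{rmk:differential}, applied to jets of each finite order, shows that $\iota$ is differential. So it extends to $\OO_\star$. Consider the morphisms of complexes of sheaves on $Y$
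$$
\big(\wedge^\bullet T_Y[[\hbar]],\hbar[\pi,-]\big)\xrightarrow{\ \Psi\ }\sA_0(\mathfrak D)[[\hbar]]\longrightarrow C^\bullet(\hA_\beta,\mathsf W)\longleftarrow\CC^\bullet .
$$
The second complex has the differential defined by $\mu_\gamma$. The map $\Psi$ is $\UU_1^\alpha\circ j$ followed by the gauge transformation. The middle map evaluates a fiberwise cochain on the image of $\iota$, and the last map composes a cochain with $\iota$. All three preserve the unit. The last one is a quasi-isomorphism, because modulo $\hbar$ both sides compute polyvector fields on Stein sets.

We have $\UU_1^\alpha(j\pi)=\partial_\hbar\mu$. So $\Psi(\pi)$ differs from $\partial_\hbar\mu_\gamma$ by the coboundary of $\pm\partial_\hbar\gamma$. Differentiate the identities $\iota(ab)=\iota(a)\star\iota(b)$ and $\DD_\gamma\iota=0$ in $\hbar$. This shows that, in the third complex, $\partial_\hbar\mu_\gamma$ differs from $\pm\iota\circ\phi\pm\partial_\hbar\beta$ by the coboundary of $\pm\partial_\hbar\iota$.

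After inverting $\hbar$, the bivector $\hbar\pi$ identifies the first complex with the holomorphic de Rham complex, and $\pi$ with $\pm\hbar^{-2}\omega$. Therefore $\kappa=\pm\hbar^{-2}[\omega]\pm\partial_\hbar[\beta]$.
\end{proof}

\section{Quantizing with convergent structure constants}

We now prove the convergence criterion.

\begin{thm}\label{thm:criterion}
Suppose that $\hA$ has a tame model over $\hR$. Then $\hA$ has a tame convergent model if and only if $\theta\in H^2(Y,K)$. In this case the convergent model can be chosen with the same Rees algebra $S$.
\end{thm}

We need two lemmas on power series. The first uses the N\'eron blow-up along an arc, which is familiar from approximation theory.

\begin{lem}\label{lem:tube}
Let $F\subset\hK$ be a finitely generated extension of $\C(\hbar)$, with transcendence basis $x\in\hR^r$. Fix a finite set $\Sigma\subset F$ and an integer $m\geq 0$. Write $x=x_{\le N}+\hbar^N\hat z$, where $x_{\le N}$ is the Taylor polynomial of degree $N$. For all large $N$ the following hold.
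\begin{enumerate}
\item There is a $\C(\hbar)$-embedding $f\mapsto\tilde f$ of $F$ into the fraction field of $\C\{\hbar,z\}$, with $\tilde x=x_{\le N}+\hbar^Nz$, such that for $f\in\Sigma$,
$$
\tilde f\in\C\{\hbar,z\}[\hbar^{-1}],\qquad\tilde f-f\in\hbar^m\C[[\hbar,z]],\qquad\tilde f(\hbar,\hat z)=f.
$$
\item Let $z'\in(\hbar R)^r$ have components which are algebraically independent over $\C(\hbar)$. Then there is an embedding $\sigma:F\to K$ with $\sigma(x)=\tilde x(\hbar,z')$ and $\sigma(f)=\tilde f(\hbar,z')$ for $f\in\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $F=\C(\hbar,x,y)$, where $y\in\hR$ satisfies an irreducible polynomial equation $P(\hbar,x,y)=0$. Let $\nu$ be the order in $\hbar$ of $P_y(\hbar,x,y)\ne0$, and take $N>2\nu+1$. Then
$$
\hbar^{-2\nu-1}P(\hbar,\ x_{\le N}+\hbar^Nz,\ y_{\le N}+\hbar^{\nu+1}v)
$$
is a polynomial in $\hbar,z,v$. It is divisible by $\hbar^{N-2\nu-1}$ when $v=0$, and its $v$-derivative at the origin is non-zero. The implicit function theorem gives a root $\tilde y\in\C\{\hbar,z\}$ congruent to $y$ modulo $\hbar^{N-\nu}$. By uniqueness of the formal solution, $\tilde y(\hbar,\hat z)=y$.

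We obtain a map $\C[\hbar,x,y]\to\C\{\hbar,z\}$. It is injective, since substituting $\hat z$ recovers the inclusion into $\hR$. Each fixed non-zero element becomes a fixed power of $\hbar$ times a unit once $N$ is large. This proves (1).

In (2), substitution of $z'$ is injective on $\C[\hbar,x]$. It is then injective on the domain $\C[\hbar,x,y]$, which is algebraic over $\C[\hbar,x]$. So it extends to $F$.
\end{proof}

\begin{lem}\label{lem:generic}
Suppose that a finite system of equations in $\C\{\hbar,z\}$ has a solution $\hat z\in(\hbar\hR)^r$ whose components are algebraically independent over $\C(\hbar)$. Then it has a solution $z'\in(\hbar R)^r$ with the same property.
\end{lem}
\begin{proof}
P\l oski's form of Artin's theorem \cite{Ploski} gives a convergent family of solutions $z(\hbar,w)\in\C\{\hbar,w_1,\dots,w_s\}^r$, vanishing at the origin, and $\hat w\in(\hbar\hR)^s$ with $\hat z=z(\hbar,\hat w)$. In particular, $\C[\hbar,z]$ embeds in $\C\{\hbar,w\}$. Write its image as an increasing union of finite-dimensional spaces $E_k$. We need $w(\hbar)\in(\hbar R)^s$ whose substitution is injective on every $E_k$.

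Start from $w^0=0$ and put
$$w^k=w^{k-1}+(\hbar^l,\hbar^{l^2},\dots,\hbar^{l^s}),$$
where $l$ is chosen as follows. Expand the elements of $E_k$ in $\hbar$ and $w-w^{k-1}$. Order monomials lexicographically, with the last variable the most significant. Choose a basis of $E_k$ whose least monomials are distinct. If $l$ exceeds all exponents in these monomials, substitution of $w^k$ sends the basis to series of distinct orders. So it is injective on $E_k$.

This injectivity persists under changes of $w^k$ of sufficiently high order. If $l$ grows fast enough with $k$, the limit of the $w^k$ therefore has the required property. Its coefficients are $0$ or $1$, so it converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose first that there is a tame convergent model, and let $H=HC_{2n}(A\otimes_RK)$. Then $H\otimes_K\hK=\widehat H$. Choose a basis of $H$ which spans the same $\hR$-lattice as the flat sections. The connection matrix has entries in $K\cap\hR=R$, so the flat sections converge. The Hodge line is defined over $K$. By \eqref{eq:period}, $e^\theta$ is proportional to a convergent vector. Its component of degree zero is $1$, so $\theta$ converges.

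Now suppose that $\theta$ converges, and let $\RR$ be a tame model over $\hR$. Let $Q\subset\hK$ be the finite-dimensional $\C$-space spanned by products of two coordinates of $e^\theta$. Let $\nu$ be the difference between the largest and smallest orders of its non-zero elements, and put $m=\nu+3$.

\emph{Step 1: a field of definition.} Let $F\subset\hK$ be generated over $\C(\hbar)$ by the coefficients of a finite presentation of $\RR$. This presentation defines algebras $\RR_F$ and $A_F$ over $F$. Their base changes to $\hK$ are $\RR[\hbar^{-1}]$ and $A[\hbar^{-1}]$. By tameness,
\begin{equation}\label{eq:dimension}
\dim_FHH_p(A_F)=b_{2n-p}(Y).
\end{equation}
So $H_F=HC_{2n}(A_F)$ is finite-dimensional and has a flat connection along the derivations of $F$ over $\C$. It contains a Hodge line $Fc$, and $H_F\otimes_F\hK=\widehat H$.

We also choose finitely many Hochschild cycles $a_i$ of $A_F$ with two properties. Their coefficients, with respect to tensors of basic monomials, lie in $F\cap\hR$. Their reductions modulo $\hbar$ give a basis of the Poisson homology of $Y$. Such cycles exist in $\hC_\bullet(\hA)$ because the spectral sequence degenerates. By tameness they exist in $C_\bullet(A)$. Finally, the cycles with a given finite support form a vector space defined over $F$, and $F$ is dense in $\hK$.

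\emph{Step 2: convergence of the periods near the arc.} Let $x\in\hR^r$ be a transcendence basis of $F$ over $\C(\hbar)$. By density, we can choose a basis of $H_F$ which spans the same $\hR$-lattice as the flat sections of $\widehat H$. In this basis, write
$$
\nabla=d+\Gamma_0\,d\hbar+\sum_i\Gamma_i\,dx_i .
$$
The operator $G_\delta$ is linear in $\delta$. By the chain rule, the connection matrix of $\widehat H$ is therefore
\begin{equation}\label{eq:along}
\Gamma_0+\sum_i\Gamma_i\frac{dx_i}{d\hbar}.
\end{equation}
It has entries in $\hR$, by our choice of basis.

Let $\Sigma$ consist of the coefficients of the relations and of the $a_i$, the coordinates of $c$, and the entries of all the $\Gamma_i$. Apply Lemma \ref{lem:tube}. In the coordinates $(\hbar,z)$, the connection form becomes
$$
\Big(\tilde\Gamma_0+\sum_i\tilde\Gamma_i\,\frac{\partial\tilde x_i}{\partial\hbar}\Big)d\hbar+\sum_i\hbar^N\tilde\Gamma_i\,dz_i .
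$$
Take $N-1$ larger than the pole orders of the $\Gamma_i$. Then the coefficients of the $dz_i$ are holomorphic. Since $\partial\tilde x_i/\partial\hbar\equiv dx_i/d\hbar$ modulo $\hbar^{N-1}$, the coefficient of $d\hbar$ has the same polar part as \eqref{eq:along}. So it is holomorphic too.

Thus $\nabla$ is a holomorphic flat connection on a polydisc, and it has a holomorphic flat frame. By restriction to the formal arc $z=\hat z$, identify its flat sections with $H^{\mathrm{ev}}(Y,\C)$. The coordinates of $c$ in this frame form a vector
$$
\wp(\hbar,z)\in H^{\mathrm{ev}}(Y,\C)\otimes\C\{\hbar,z\}[\hbar^{-1}].
$$
By \eqref{eq:period}, $\hat z$ solves
\begin{equation}\label{eq:analytic}
\wp(\hbar,z)\wedge e^{\theta(\hbar)}=0,
\end{equation}
where the wedge is taken in the exterior square of $H^{\mathrm{ev}}(Y,\C)$. Because $\theta$ converges, these are analytic equations after clearing a power of $\hbar$. Lemmas \ref{lem:generic} and \ref{lem:tube}(2) give a convergent solution $z'$ and an embedding $\sigma:F\to K$.

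\emph{Step 3: the convergent model.} Define $\RR'$ over $R$ by applying $\sigma$ to the relations. Its special fiber is $S$, and its generic fiber is $\RR_F\otimes_\sigma K$. These have the same dimension in each degree, so the graded pieces of $\RR'$ are free. The element $t$ is central in the generic fiber, hence in $\RR'$. Thus $\RR'$ is a convergent model of a formal quantization $\hA'$, which agrees with $\hA$ modulo $\hbar^m$.

The cycles $\sigma(a_i)$ have the same reductions as the $a_i$. Since the spectral sequence for $\hA'$ degenerates, they form a basis of $H_\bullet(\hC_\bullet(\hA'))[\hbar^{-1}]$. So the map to this space from $HH_\bullet(A_F)\otimes_\sigma\hK$ is surjective. It is bijective by \eqref{eq:dimension}. Hence $\RR'$ is tame.

\emph{Step 4: the characteristic class is unchanged.} By Step 3, the restriction of our flat bundle to the arc $z=z'$ is the space $\widehat H'$ attached to $\hA'$, with its connection and Hodge line. This gives a second identification of the flat sections with $H^{\mathrm{ev}}(Y,\C)$. It differs from the first by a constant linear map $g$. By \eqref{eq:period} and \eqref{eq:analytic},
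$$
g(e^\theta)=\lambda e^{\theta'}\qquad\text{for some }\lambda\in\hK^\times.
$$
Let $g_0$ and $g_2$ be the components of $g$ with values in $H^0$ and $H^2$. Then
$$
\lambda=g_0(e^\theta),\qquad\lambda(\theta'-\theta)=g_2(e^\theta)-g_0(e^\theta)\,\theta .
$$
Both right sides have coordinates in $Q$. So a non-zero coordinate of $\theta'-\theta$ has order at most $\nu$. But Lemma \ref{lem:torelli} shows that its order is at least $m-2=\nu+1$. Hence $\theta'=\theta$, and the same lemma shows that $\hA'$ is equivalent to $\hA$.
\end{proof}

Combining this with Theorem \ref{thm:tame} and Proposition \ref{prop:class} gives our main result.

\begin{thm}\label{thm:main}
Let $M$ be a Poisson compactification of $Y$ with $H^2(M,\OO_M)=0$. Then $\hA_\beta$ has a tame convergent model if and only if the series $[\beta]|_Y$ converges. In that case it has one with Rees algebra $\bigoplus_mH^0(M,L^m)$. In particular, this holds for the canonical quantization.
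\end{thm}

\section{Examples: Fano manifolds, surfaces and K\"ahler manifolds}

\begin{eg}
Let $M$ be a Fano manifold of dimension $2n$ with a Poisson structure such that $\pi^n\ne0$. The divisor of $\pi^n$ is anticanonical, hence ample, and $H^2(M,\OO_M)=0$ by Kodaira vanishing. So Theorem \ref{thm:main} applies. These conditions are preserved by products and by small Poisson deformations.
\end{eg}

\begin{eg}
Suppose that $(Y,\omega)$ is defined over $\mathbb R$, and that $X$ is a compact component of its real locus. Then $\OO(Y)$ is a dense Poisson subalgebra of $C^\infty(X)$. When Theorem \ref{thm:main} applies, it gives a non-formal quantization of $X$ of finite type. For $X=\mathbb P^n$ we can take $M=\mathbb P^n\times\mathbb P^n$, with
$$
\pi=(1+z\cdot w)\sum_{i,j}(\delta_{ij}+z_iw_j)\,\partial_{z_i}\wedge\partial_{w_j}
$$
up to a constant factor. Here $Y$ is the twisted cotangent bundle of $\mathbb P^n$, which is the complexification underlying \cite{CLL}. Since $H^2(M,\C)\to H^2(Y,\C)$ is non-zero, both alternatives in Theorem \ref{thm:main} occur.
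\end{eg}

For surfaces, the hypothesis of Theorem \ref{thm:main} is also necessary.

\begin{thm}\label{thm:surfaces}
For a smooth affine symplectic surface $Y$, the following are equivalent.
\begin{enumerate}
\item Some formal quantization of $Y$ has a model over $\hR$.
\item On some smooth projective compactification of $Y$, the form $\omega$ has a pole along every boundary curve.
\item Some formal quantization of $Y$ has a convergent model.
\end{enumerate}
If they hold, the canonical quantization has a tame convergent model.
\end{thm}
\begin{proof}
Clearly (3) implies (1). Assume (1). Then $S$ is a graded Poisson algebra with Casimir $t$. Let $\overline Y$ be the normalization of $\operatorname{Proj}S$; it is Poisson by \cite{Kaledin}. For homogeneous $s\in S$, the function $h=t^{\deg s}/s$ defines the boundary on the chart $s\neq0$. The derivation $h^{-1}\{h,-\}=-s^{-1}\{s,-\}$ is regular on this chart, hence on its normalization \cite{Seidenberg}. So every boundary curve of $\overline Y$ is Poisson, which means that $\pi$ vanishes along it.

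Let $M\to\overline Y$ be the minimal resolution. The divisor of $\pi$ on $M$ is anticanonical, so it has non-positive intersection with each exceptional curve. Its image in $\overline Y$ is effective and passes through all singular points. By the negativity lemma, it is effective and contains all exceptional curves. This proves (2).

Assume (2). The complement of an affine open set in a smooth projective surface is the support of an ample divisor \cite{Goodman}. Also $H^2(M,\OO_M)=H^0(M,K_M)^*=0$, since $-K_M$ is effective and non-zero. So Theorem \ref{thm:main} applies.
\end{proof}

For instance, no affine open subset of a K3 surface has a quantization with a model. The situation is quite different if no finiteness is required. Let $T_k(f)$ denote the Toeplitz operator of $f$ on $H^0(X,L^{\otimes k})$. The following theorem is proved in Appendix \ref{app}.

\begin{thm}\label{thm:free}
Let $X$ be a compact connected K\"ahler manifold of positive dimension with a prequantum line bundle $L$. There are a bidifferential star product $\star'$, equivalent to the Berezin--Toeplitz product, and a dense Poisson subalgebra $\PP\subset C^\infty(X)$ with $\PP\star'\PP\subset\PP[\hbar]$. For all $k\ge1$ there are surjective algebra homomorphisms
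$$
\rho_k:(\PP,\star'_{1/k})\to\End H^0(X,L^{\otimes k}),
$$
such that $\|\rho_k(f)-T_k(f)\|=O(1/k)$ for each $f\in\PP$.
\end{thm}

\begin{rmk}
The construction of $\star'$ works for every bidifferential star product on a compact connected symplectic manifold, even if its characteristic class diverges. Like the strict quantizations of H.~Li \cite{Li}, it gains generality by making the quantum algebras very large.
\end{rmk}

\appendix
\section{Proof of Theorem \ref{thm:free}}\label{app}

The symplectic form is analytic for some real analytic structure on $X$ \cite{KL}. We can choose an analytic symplectic connection, and analytic representatives of all de Rham classes. The Berezin--Toeplitz product is bidifferential \cite{KS}. By the classification of star products \cite{Deligne,NT}, it is equivalent to a Fedosov product $\star=\sum\hbar^jC_j$ with analytic coefficients.

\begin{lem}\label{lem:interpolation}
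There is a dense unital algebra $\PP$ of analytic functions, of countable dimension and closed under all $C_j$, with the following property. Every linear map from a finite-dimensional subspace of $\PP$ to $\PP$ is the restriction of a differential operator which preserves $\PP$.
\end{lem}
\begin{proof}
Let $e_1,\dots,e_l$ be linearly independent analytic functions. By analyticity and compactness, their jets of some fixed order are independent at every point. So there are finitely many analytic differential operators $P_a$ for which the matrix $J=(P_ae_j)$ has rank $l$ everywhere. The left inverse $(J^*J)^{-1}J^*$ gives analytic differential operators $Q_i$ with $Q_ie_j=\delta_{ij}$.

Let $E_1$ be spanned by $1$ and the coordinates of an analytic embedding of $X$. Let $E_{m+1}$ be spanned by $E_m$, by the $C_j(E_m,E_m)$ with $j\le m$, and by the images of $E_m$ under the operators $Q_i$ attached to $E_1,\dots,E_m$. Take $\PP=\bigcup E_m$. The operators $\sum g_iQ_i$ with $g_i\in\PP$ give the required extensions.
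\end{proof}

Fix a basis $a_1,a_2,\dots$ of $\PP$.

\begin{lem}
There are $x_i\in a_i+\hbar\PP[[\hbar]]$ whose $\star$-words are linearly independent over $\hR$.
\end{lem}
\begin{proof}
For a finite set of words, independence is the non-vanishing of a minor. So it is an open condition in the $\hbar$-adic topology. By Baire's theorem, it suffices to show that it is dense.

The Weyl algebra over $\hK$ acts irreducibly on polynomials, with commutant $\hK$. By Jacobson's density theorem, its elements can reproduce the regular representation of any truncated free algebra on a finite-dimensional subspace. So our words are independent for some substitution in the Weyl algebra. After rescaling the variables, we may take it over $\hR$.

Near a point of $X$, the product $\star$ is equivalent to the Moyal product. Taylor expansion then maps $\PP[[\hbar]]$ to a subalgebra of the formal Weyl algebra which is dense for coefficientwise convergence. Hence the words are independent for some substitution $x^0$ in $\PP[[\hbar]]$. Given any $x$, they are independent at $x+s(x^0-x)$ for all but finitely many $s\in\hR$. This proves density.
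\end{proof}

Define the $\C[\hbar]$-algebra
$$
\BB=\C[\hbar^{\pm1}]\langle x_1,x_2,\dots\rangle\cap\PP[[\hbar]].
$$
Then $\BB/\hbar^m\BB=\PP[\hbar]/\hbar^m$ for all $m$. Consider the elements of $\BB$ involving a fixed finite set of words. By independence over $\hR$, their coefficients have poles of bounded order. So they form a finitely generated saturated submodule. It follows that $\BB$ is free, with a basis $b_1,b_2,\dots$.

\begin{lem}
There is a series $T=1+\sum_{m\ge1}\hbar^mT_m$ of differential operators with $T(1)=1$ and $T(\PP[\hbar])=\BB$.
\end{lem}
\begin{proof}
Suppose that $T$ has been defined modulo $\hbar^m$, with coefficients preserving $\PP$. Suppose also that we have a finite-dimensional $E\subset\PP$ and a split injection $\varphi:E[\hbar]\to\BB$ with $\varphi\equiv T$ modulo $\hbar^m$. We start with $m=1$, $E=\C$ and $\varphi(1)=1$.

Choose $b\in\BB$ so that $\varphi(E[\hbar])\oplus\C[\hbar]b$ is a direct summand containing $b_m$. The reduction of $b$ is not in $E$. Choose $v=\sum_{i\le m}\hbar^iv_i\in\PP[\hbar]$ with $Tv\equiv b$ modulo $\hbar^m$, and with $v_m$ outside the span of $E,v_0,\dots,v_{m-1}$. Then $v(\lambda)\notin E$ for all $\lambda\in\C$. Let $E'$ be spanned by $E$, the $v_i$ and $a_m$. It follows that $E[\hbar]\oplus\C[\hbar]v$ is a direct summand of $E'[\hbar]$.

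Put $\varphi(v)=b$. For each element $e$ of a basis of a complement, choose an element of $\BB$ congruent to $Te$ modulo $\hbar^m$. Define $\varphi(e)$ by adding to it $\hbar^m$ times a basis vector of $\BB$ not used elsewhere in these choices or in the previous image. The extended map is injective at $\hbar=0$, and the new basis vectors make it injective at every other value. So it is a split injection, and it is still congruent to $T$ modulo $\hbar^m$.

By Lemma \ref{lem:interpolation}, we can choose $T_m$ so that $\varphi\equiv T$ modulo $\hbar^{m+1}$ on $E'$. In the limit, $T=\varphi$ maps $\PP[\hbar]$ onto $\BB$.
\end{proof}

The product $f\star'g=T^{-1}(Tf\star Tg)$ is bidifferential and preserves $\PP[\hbar]$. For $\lambda\ne0$, the algebra $(\PP,\star'_\lambda)=\BB/(\hbar-\lambda)$ is free on the $x_i$.

Consider sequences of operators with an asymptotic expansion $\sum_jk^{-j}T_k(f_j)$ in norm. They form an algebra, and the symbol $\sum_j\hbar^jf_j$ is a homomorphism onto the Berezin--Toeplitz algebra \cite{BMS,KS}. We transport symbols to $\star$ by the fixed equivalence. Choose sequences $X_{i,k}$ with symbols $x_i$. Changing one term of a sequence does not affect its symbol, so we may assume that $X_{2k,k}$ and $X_{2k+1,k}$ generate $\End H^0(X,L^{\otimes k})$. Define $\rho_k$ by $\hbar\mapsto1/k$ and $x_i\mapsto X_{i,k}$. It is surjective.

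For $f\in\PP$, some multiple $\hbar^lTf$ is a polynomial in $\hbar$ and the $x_i$. Hence $k^{-l}\rho_k(f)$ has symbol $\hbar^lTf$, and so $\rho_k(f)$ has symbol $Tf=f+O(\hbar)$. This proves Theorem \ref{thm:free}. \qed

\end{document}
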